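\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\AA{{\mathbb A}}
\def\Cl{{\rm Cl}}
\def\spn{{\rm span}}

\begin{document}

\title{Synthetic Schubert varieties and the crystallographic restriction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bernstein and Bj\"orner asked whether the lower Bruhat intervals of every Coxeter group are closure posets of cellular decompositions of complex algebraic varieties. We prove that no projective variety, however singular, has a decomposition into affine spaces whose closure poset is the Bruhat order of type $H_3$ or $H_4$. When cell closures are required to be normal, as Schubert varieties are, we settle the question for all Coxeter groups: such varieties exist exactly when each irreducible component is crystallographic or dihedral. No group action is assumed. The main tool is a labeling of the Hasse diagram by rational homology classes, from which a Clifford algebra construction recovers the rotations of a dihedral subgroup inside $PGL_2(\QQ)$.
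\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper concerns the following question from \cite{Bj}, which is attributed to Bernstein in \cite{He}.

\begin{question}\label{question}
Which CW posets are closure posets of cellular decompositions of complex algebraic varieties? Are the lower Bruhat intervals of every Coxeter group among them? That is, does every Coxeter group have ``synthetic Schubert varieties''?
\end{question}

As in \cite{BE}, a \emph{cellular decomposition} of a complete complex variety $X$ is a finite partition into locally closed subvarieties, each isomorphic to an affine space, such that the closure of each cell is a union of cells. We say that $X$ \emph{realizes} the poset of inclusions among the cell closures. A Coxeter group is \emph{crystallographic} if $m(s,t)\in\{2,3,4,6,\infty\}$ for all simple reflections $s\ne t$. Our main results are the following.

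\begin{theorem}\label{main}
For a Coxeter group $W$, the following are equivalent.
\begin{enumerate}
\item Each irreducible component of $W$ is crystallographic or has rank two.
\item Each lower Bruhat interval of $W$ is realized by a complete variety whose cell closures are normal.
\item Each lower Bruhat interval of $W$ is realized by a projective variety whose three-dimensional cell closures are normal.
\end{enumerate}
\end{theorem}

For finite groups, no hypothesis on singularities is needed.

\begin{theorem}\label{finite}
The Bruhat order of a finite Coxeter group is realized by a projective variety if and only if the group has no component of type $H_3$ or $H_4$.

Moreover, suppose a Coxeter group has simple reflections $r,s,t$ with $m(r,s)=3$, $m(r,t)=2$ and $m(s,t)\notin\{2,3,4,6,\infty\}$. Then some lower Bruhat interval is realized by no projective variety.
\end{theorem}

Earlier work on Question~\ref{question} dealt largely with its real counterpart. Fomin and Shapiro \cite{FS} proposed totally nonnegative spaces as models for Bruhat intervals in Weyl groups, and Hersh \cite{He} proved their regularity conjecture. Galashin, Karp and Lam \cite{GKL} and Bao and He \cite{BH} extended regularity to flag varieties and to Kac--Moody groups. On the complex side, Kac--Moody Schubert varieties realize the lower intervals of crystallographic groups \cite{Ku}. Elias and Williamson \cite{EW} showed that the Hodge theory one would expect of Schubert varieties is present for every Coxeter group. Our theorems show that in the noncrystallographic case the varieties themselves are absent.

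It is often said that $H_3$ and $H_4$ have no flag varieties. For homogeneous spaces this follows from the classification of semisimple groups. Related results are Tits' exclusion of thick buildings of these types \cite{Ti} and the recovery of a Weyl group from the $\PP^1$-fibrations of a Fano manifold in \cite{OSWW}. In those settings the reflections are supplied by the hypotheses, whereas Question~\ref{question} supplies only a poset. The closest earlier obstruction for posets that we know is that of Bj\"orner and Ekedahl \cite{BE}: the rank numbers of a poset realized by a projective variety of pure dimension $d$ satisfy $f_i\le f_j$ for $i\le j\le d-i$. This cannot detect $H_3$, whose rank numbers are those of $\PP^1\times\PP^5\times\PP^9$.

Our obstruction is a criterion of a different kind. Let $P$ be a CW poset with least element $e$. Let $E$ be the rational vector space with a basis vector $\alpha_p$ for each atom $p$, and put $E(w)=\spn\{\alpha_p: p\le w\}$. An interval $[u,w]=\{u,v,v',w\}$ of length two is a \emph{diamond}.

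\begin{definition}\label{labeling}
A \emph{Chevalley labeling} of $P$ assigns a vector $c(v,w)\in E$ to each cover $v\lessdot w$, with $c(e,p)=\alpha_p$, so that:
\begin{enumerate}
\item For each $w$, the labels $c(v,w)$ entering $w$ span $E(w)$.
\item For each diamond, the tensor
\[T(u,w)=c(u,v)\otimes c(v,w)+c(u,v')\otimes c(v',w)\]
is symmetric.
\item Each $T(u,w)$ is a linear combination of the tensors $T(e,p)$ with $p\le w$ of rank two.
\end{enumerate}
\end{definition}

\begin{theorem}\label{criterion}
Let $X$ realize a CW poset $P$, and suppose each cell closure $X_w$ is projective or normal. Then $P$ has a Chevalley labeling such that, whenever $X_w$ is normal, each diamond $\{u,v,v',w\}$ with top $w$ satisfies
\begin{equation}\label{normal}
\spn\{c(u,v),c(v,w)\}=\spn\{c(v,w),c(v',w)\}.
\end{equation}
\end{theorem}

The criterion also settles the first part of Question~\ref{question} for polyhedral complexes and normal cell closures.

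\begin{corollary}\label{polyhedral}
The face poset of a finite polyhedral complex is realized by a variety with normal cell closures if and only if the complex is simplicial.
\end{corollary}

Section~\ref{background} collects background, and Section~\ref{geometry} proves Theorem~\ref{criterion} and Corollary~\ref{polyhedral}. The rest of the argument is linear algebra over $\QQ$. Section~\ref{combinatorics} studies Chevalley labelings of Bruhat order, Section~\ref{spinors} turns them into projective configurations, and Section~\ref{proofs} proves Theorems~\ref{main} and~\ref{finite}.

\subsection{Proof overview}

The labels are the coefficients in the action of $H^2(X)$ on $H_*(X)$. Consider three simple reflections $r,s,t$, with $D=\langle s,t\rangle$ dihedral of order $2m$ and with $r$ not commuting with $s$. On a suitable lower ideal there are only five elements of length two, so $H^2$ satisfies a quadratic relation. In the Clifford algebra of this relation, the product of the labels along a saturated chain depends, up to sign, only on its endpoints.

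These products turn elements of $W$ into points and planes of $\PP^3$, and covers into incidences. A coset of $D$ becomes a set of points on a line together with a set of planes through it. If the lines of three cosets are skew, then passing from one line to the next and back to the start is a projective involution. For the cosets $D,rD,srD$, Bruhat order forces this involution to act as left multiplication by $s$. Other cosets produce $t$. The product of the two involutions has order $m$ in $PGL_2(\QQ)$, which is the crystallographic restriction.

Most of the work lies in handling degeneracies. A priori, labels can vanish, diamonds can collapse and lines can meet. We control these possibilities using the three conditions of Definition~\ref{labeling}. One degenerate case survives, and it forces a particular three-dimensional cell closure to be nonnormal. For the groups in Theorem~\ref{finite}, three further cosets recover $s$ even in that case.

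\subsection{Remaining questions}

We do not know whether (3) in Theorem~\ref{main} can be freed of its normality hypothesis for all infinite groups. Our methods also say nothing about cell closures that are neither normal nor projective, since Condition 1 of Definition~\ref{labeling} is then unavailable.

\section{Background and Terminology}\label{background}

\subsection{Background on posets and Coxeter groups}

A \emph{CW poset} is the face poset of a finite regular CW complex with a least element adjoined. It is graded, and its intervals of length two have four elements. Any two maximal chains of $[e,w]$ are connected by \emph{flips}, each of which changes one element of the chain. Lower Bruhat intervals are CW posets, and the statement about flips holds in every Bruhat interval by shellability \cite[\S2.7]{BB}.

The elements covered by $w$ in Bruhat order, its \emph{coatoms}, are found by deleting one letter from a reduced word for $w$ so that the word stays reduced. Inversion is an automorphism of Bruhat order, and any finite subset of $W$ has an upper bound. See \cite[Ch.~2]{BB}.

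\subsection{Background in algebraic geometry}

Varieties are reduced and separated, and (co)homology has rational coefficients. Let $X$ realize a CW poset, with cells $X_w^o$ and cell closures $X_w$. The least cell is complete, hence a point. The complement of a dense affine open set has pure codimension one, so $\dim X_w$ is the rank of $w$. The classes $[X_w]$ form a basis of $H_*(X)$, and those with $w\le w'$ form a basis of $H_*(X_{w'})$; see \cite[Example 19.1.11]{Fu} or \cite{BE}.

We use the negativity lemma \cite[Lemma 3.39]{KM} in the following form. Let $\pi:Y\to U$ be a proper birational morphism of normal varieties, and let $B$ be a $\QQ$-Cartier divisor of degree zero on every contracted curve. If $\pi_*B$ is effective, then $B$ is effective and its support is a union of fibers. In particular, $\pi_*B=0$ implies $B=0$.

\subsection{Background on Clifford algebras}

Let $\dim E=3$ and let $Q$ be a quadratic form on $E$, possibly degenerate. Identify its Clifford algebra $\Cl=\Cl^+\oplus\Cl^-$ with $\Lambda E$ as a vector space in the usual way. Thus $\alpha\beta=Q(\alpha,\beta)+\alpha\wedge\beta$ for vectors $\alpha,\beta$, where $Q(\cdot,\cdot)$ is the polar form. A vector $\alpha$ is \emph{isotropic} if $Q(\alpha)=0$; this includes $\alpha=0$. Otherwise it is \emph{anisotropic}, and then it is invertible.

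Let $\tau:\Cl\to\Lambda^3E\cong\QQ$ be the top component and let $X\mapsto\widetilde X$ be reversal. The \emph{spinor pairing} \cite{Ch} is $\langle X,Y\rangle=\tau(X\widetilde Y)$. Computing in an orthogonal basis shows that it is alternating and nondegenerate, and that it pairs $\Cl^+$ with $\Cl^-$. If $\gamma$ is a vector and $\Pi$ is a product of vectors, then
\begin{equation}\label{pairing}
\langle X\gamma,Y\gamma\rangle=Q(\gamma)\langle X,Y\rangle,\qquad \langle\gamma\Pi,\Pi\rangle=0,
\end{equation}
the latter because $\Pi\widetilde\Pi$ is a scalar. For a plane $F\subset E$, the subalgebra $\Lambda F$ is Lagrangian, and its even and odd parts $\Lambda^\pm F$ are two-dimensional.

\begin{lemma}\label{nondeg}
If $F,F'$ are planes and $a\notin F\cup F'$, then $(X,Y)\mapsto\langle Xa,Y\rangle$ is nondegenerate on $\Lambda^+F\times\Lambda^+F'$ and on $\Lambda^-F\times\Lambda^-F'$.
\end{lemma}

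\begin{proof}
On the odd parts the pairing is $X\wedge a\wedge Y$, and both planes map isomorphically to $E/\QQ a$. For the even parts, let $I,I'$ span $\Lambda^2F,\Lambda^2F'$. The pairing vanishes on $(1,1)$ and is nonzero on $(I,1)$ and on $(1,I')$.
\end{proof}

\section{A realizability criterion for CW posets}\label{geometry}

Identify $E$ with $H_2(X)$ by $\alpha_p=[X_p]$, so that $E^*=H^2(X)$ and $E(w)=H_2(X_w)$. Define $c(v,w)\in E(w)$ by
\[
\lambda\cap[X_w]=\sum_{v\lessdot w}\lambda(c(v,w))\,[X_v]\qquad(\lambda\in H^2(X)).
\]
The use of these operators to study closure posets goes back to \cite{St} and \cite{BE}. For a flag variety the labels are positive coroots, by Chevalley's formula. In general they have no such positivity.

\begin{example}
The complement in $\PP^1\times\PP^1$ of the diagonal $\Delta$ and a fiber $F$ is $\AA^2$. The labels entering the top cell from $\Delta$ and from $F$ are $[F]$ and $[\Delta]-2[F]$. The ample class of $\Delta$ vanishes on the second.
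\end{example}

\begin{proof}[Proof of Theorem~\ref{criterion}]
The coefficient of $[X_u]$ in $\lambda\mu\cap[X_w]$ is $(\lambda\otimes\mu)(T(u,w))$. Commutativity gives Condition 2. If an element of ${\rm Sym}^2H^2(X)$ kills $T(e,p)$ for all $p\le w$ of rank two, then its image in $H^4(X_w)$ is zero, so it kills $T(u,w)$. This gives Condition 3.

For Condition 1, suppose $\lambda\cap[X_w]=0$. We must show that $\lambda$ vanishes on each curve $C=X_p$ with $p\le w$ an atom. We may assume $\dim X_w\ge2$.

First let $X_w$ be projective, with hyperplane class $h$. If $\dim X_w\ge3$, then a general hypersurface of large degree containing $C$ meets $X_w\setminus C$ irreducibly, by Bertini's theorem \cite[Theorem 3.3.1]{La}. It therefore meets $X_w$ irreducibly, since no component of the intersection lies in $C$. Repeating this gives an irreducible surface $S\supset C$ whose class is a positive multiple of $h^{\dim X_w-2}\cap[X_w]$. Thus $\lambda^2$ and $\lambda h$ vanish on $[S]$. The mixed Hodge structure \cite{De} on $H^2(X_w)$ is pure of type $(1,1)$, because it embeds in the direct sum of the groups $H^2(X_p)$. By the Hodge index theorem, $\lambda$ pulls back to zero on a resolution of $S$. Some curve of the resolution maps onto $C$, so $\lambda([C])=0$.

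Next let $X_w$ be normal, and let $\lambda$ be arbitrary for the moment. Take a resolution $\pi:Y\to X_w$ that is an isomorphism over the smooth locus. As $X_w^o$ is an affine space, $\pi^*\lambda$ is the class of a $\QQ$-divisor $B$ supported outside $\pi^{-1}(X_w^o)$. This divisor has degree zero on contracted curves, and
\[\pi_*B=\sum_{v\lessdot w}\lambda(c(v,w))X_v.\]
If $\lambda\cap[X_w]=0$, the negativity lemma gives $B=0$, and again $\lambda([C])=0$.

Finally we prove \eqref{normal}. Suppose $\lambda(c(v,w))=0$, and put $\kappa=\lambda(c(v',w))$. It suffices to show that $\lambda(c(u,v))$ vanishes exactly when $\kappa$ does. We may assume $\kappa\ge0$. The four cells of the diamond form an open subset $U$ of $X_w$. By negativity, $B$ is effective over $U$ and zero over $X_w^o\cup X_v^o$. So the strict transform $Y_v$ of $X_v$ is not in the support of $B$. The cycle $\pi_*(B\cdot Y_v)$ is supported on $X_v\setminus X_v^o$ and represents $\lambda\cap[X_v]$. Its coefficient along $X_u$ is therefore $\lambda(c(u,v))$. If $\kappa=0$, then $B$ is zero over $U$, and this coefficient vanishes. If $\kappa>0$, then the support of $B$ contains $\pi^{-1}(X_u^o)$. Some component of $B\cdot Y_v$ then dominates $X_u$, and the coefficient is positive.
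\end{proof}

\begin{proof}[Proof of Corollary~\ref{polyhedral}]
By \eqref{normal}, a flip does not change the span of the labels along a maximal chain of $[e,w]$. (For root labels in Bruhat order, compare \cite[\S5]{CDM}.) So this span contains $\alpha_p$ for every atom $p\le w$. Hence a face of dimension $k$ has at most $k+1$ vertices, and is a simplex. Conversely, a simplicial complex on $n$ vertices is realized by the union, over its faces $\sigma$, of the subvarieties $(\PP^1)^\sigma\times\{\infty\}^{[n]\setminus\sigma}$ of $(\PP^1)^n$.
\end{proof}

\section{Combinatorial lemmas on Chevalley labelings}\label{combinatorics}

In Sections~\ref{combinatorics}--\ref{comb-theorem}, $W$ has three simple reflections $r,s,t$, with
\[5\le m=m(s,t)<\infty,\qquad m(r,s)\ge3.\]
We fix a Chevalley labeling of the lower ideal $P$ of elements of length at most $m+5$. Its \emph{mirror} is the Chevalley labeling $(u,v)\mapsto c(u^{-1},v^{-1})$. Let $x,y,z$ be the basis dual to $\alpha_s,\alpha_t,\alpha_r$. Thus
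\[E(rt)=\ker x,\qquad E(rs)=\ker y,\qquad E_0:=E(st)=\ker z.\]

\subsection{Rules for diamonds}

A quadratic form $Q$ is a \emph{relation} on a lower ideal if its polar form kills $T(e,p)$ for each $p$ of length two in the ideal. By Condition 3, it then kills the tensor of every diamond in the ideal.

\begin{lemma}\label{rules}
In a diamond $\{u,v,v',w\}$, write $\alpha=c(u,v)$, $\gamma=c(v,w)$, $\beta=c(u,v')$ and $\delta=c(v',w)$. Let $Q$ be a relation on $[e,w]$.
\begin{enumerate}
\item[(a)] We have $\alpha\wedge\gamma=-\beta\wedge\delta$. If the labels of two edges with a common vertex are independent, their span contains all four labels.
\item[(b)] If $Q=\lambda\mu$ is a product of linear forms, then $\lambda(\alpha)\mu(\gamma)+\lambda(\beta)\mu(\delta)=0$.
\item[(c)] In $\Cl$ we have $\alpha\gamma=-\beta\delta$, so $Q(\alpha)Q(\gamma)=Q(\beta)Q(\delta)$. If $\alpha$ is anisotropic and $\delta$ is isotropic, then $\gamma$ is a multiple of $\delta$.
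\end{enumerate}
\end{lemma}

\begin{proof}
The identities restate that $T(u,w)$ is symmetric and is killed by $Q$. In (a), if $\alpha,\gamma$ are independent, then $\beta,\delta$ span the same plane. If $\alpha,\beta$ are independent, wedging the identity with $\alpha$ and with $\beta$ puts $\delta$ and $\gamma$ in their span. The other two cases are symmetric. In (c), multiplying on the right by $\delta$ gives $\gamma\delta=0$, so $\gamma\wedge\delta=0$. If $\delta=0$, then $\alpha\gamma=0$ gives $\gamma=0$.
\end{proof}

We use (a) constantly, often in the contrapositive: if two adjacent labels lie in a plane that misses another label of the diamond, then they are dependent. A diamond is \emph{flat} if $\alpha\wedge\gamma=0$. By flips, the wedge product and the Clifford product of the labels along a saturated chain depend, up to sign, only on its endpoints.

In the notation of Lemma~\ref{rules}, say that the coatom $v'$ of $w$ \emph{controls} the coatom $v$ \emph{via} $u$ if $c(u,v)$ is anisotropic.

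\begin{lemma}\label{control}
Suppose $E(w)=E$, and $v'$ controls all the other coatoms of $w$ with at most one exception. Then $c(v',w)$ is anisotropic.
\end{lemma}

\begin{proof}
Otherwise, by Lemma~\ref{rules}(c), the labels entering $w$ span at most a plane.
\end{proof}

\begin{lemma}\label{dihedral}
Let $w$ have length at least three and lie in a standard parabolic subgroup of rank two. If a relation on $[e,w]$ is not identically zero on $E(w)$, then both labels entering $w$ are anisotropic.
\end{lemma}

\begin{proof}
The labels $\gamma=c(v,w)$ and $\delta=c(v',w)$ are independent. Suppose $\gamma$ is isotropic. For each of the two elements $u\lessdot v'$, multiplying $c(u,v)\gamma=-c(u,v')\delta$ by $\gamma$ gives $c(u,v')\delta\gamma=0$. So $E(w)\delta\gamma=0$. Since $E(w)$ contains an invertible vector, $\delta\gamma=0$, contradicting independence.
\end{proof}

\subsection{Cosets of the dihedral subgroup}

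Let $D=\langle s,t\rangle$. For $0\le k\le m$, let $s_k=sts\cdots$ and $t_k=tst\cdots$ have $k$ letters. Thus $s_0=t_0=e$, and $\omega=s_m=t_m$ is the longest element of $D$. For $u\in D$ and $i=0,\dots,5$, let $(i,u)$ denote, respectively,
\[u,\qquad ru,\qquad sru,\qquad tsru,\qquad stsru,\qquad rstsru.\]
We use cosets 3 and 4 only when $rt=tr$, and coset 5 only when in addition $m(r,s)=3$. Each prefix has a unique reduced word, ending in $r$ if it is nonempty, so $(i,u)$ has length $i+\ell(u)$.

There are \emph{horizontal} covers $(i,u)\lessdot(i,v)$ for $u\lessdot v$, with labels $h_i(u,v)$. There are \emph{vertical} covers $(i-1,u)\lessdot(i,u)$, whose labels for $i=1,2,3$ we call $a_u,b_u,d_u$. Deleting letters from the prefixes shows that the only other coatoms of these elements are the following, for $k\ge0$ and all subscripts at most $m$:
\begin{equation}\label{covers}
\begin{array}{ll}
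&(2,t_k)\gtrdot(0,s_{k+1}),\\
(3,s_k)\gtrdot(1,t_{k+1}),\quad&(3,t_k)\gtrdot(0,t_{k+2}),\\
(4,s_k)\gtrdot(2,t_{k+1}),&(4,t_k)\gtrdot(0,s_{k+3}),\\
(5,s_k)\gtrdot(2,s_{k+2}),&(5,t_k)\gtrdot(3,s_{k+1}),\ (1,s_{k+3}).
\end{array}
\end{equation}
For $i\ge1$, the element $(i,\omega)$ has three coatoms. The labels entering it therefore form a basis of $E$. Let $E_i$ be the plane spanned by the two horizontal ones, and let $c_i\notin E_i$ be the vertical one.

\begin{lemma}\label{coset0}
The tensors $T(e,st)$ and $T(e,ts)$ are independent. For $u\in D$ with $2\le\ell(u)\le m-2$, the two labels $h_0(u,v)$ leaving $u$ are independent.
\end{lemma}

\begin{proof}
The two labels entering any element of $D$ of length at least two form a basis of $E_0$. Let $v\ne v'$ in $D$ have the same length, between $2$ and $m-1$. Suppose $h_0(u,v')=\kappa h_0(u,v)$ for both $u\lessdot v$. For $w\in D$ covering $v$, the diamonds $[u,w]$ give
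\[h_0(u,v)\wedge\big(h_0(v,w)+\kappa h_0(v',w)\big)=0\]
for both $u$. The second factor is then zero, which is impossible. Taking $v=st$ proves the first assertion.

Now suppose $h_0(u,v')=\kappa h_0(u,v)$ for one $u$ with $\ell(u)\ge2$, and let $u'$ be the other element of that length. For both $p\lessdot u$, the diamonds $[p,v]$ and $[p,v']$ give
\[h_0(p,u')\wedge\big(h_0(u',v')-\kappa h_0(u',v)\big)=0.\]
Hence $h_0(u',v')=\kappa h_0(u',v)$, and we are in the case just excluded.
\end{proof}

\begin{lemma}\label{coset1}
\begin{enumerate}
\item[(a)] All labels $h_1(u,v)$ lie in $E_1$. If $\ell(v)\ge2$, the two entering $(1,v)$ are independent.
\item[(b)] The diamonds $[e,rs]$ and $[e,rt]$ are not flat, and $a_u\notin E_0\cup E_1$ for $u\ne e$.
\item[(c)] If a relation on $[e,r\omega]$ is not identically zero on $E_0$, then $h_0(u,v)$ and $h_1(u,v)$ are anisotropic whenever $\ell(u)\ge2$.
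\end{enumerate}
\end{lemma}

\begin{proof}
For $\ell(v)\ge2$, the three labels entering $(1,v)$ form a basis. Descending from $\omega$ with Lemma~\ref{rules}(a) proves (a), and shows that $a_v\notin E_1$ for these $v$. For $u\lessdot p\lessdot v$ in $D$ we have
\begin{equation}\label{cube}
a_u\wedge h_1(u,p)\wedge h_1(p,v)=\pm\,h_0(u,p)\wedge h_0(p,v)\wedge a_v.
\end{equation}
Given $v$ with $\ell(v)\ge4$, we can choose $u,p$ to make the left side nonzero. So $a_v\notin E_0$.

Next take $\ell(u)=3$, and afterwards $\ell(u)=2$. Suppose $a_u\in E_0$. For both covers $v\in D$ of $u$ we have $a_v\notin E_0$, so the diamond $[u,rv]$ makes $h_0(u,v)$ a multiple of $a_u$. As $m\ge5$, this contradicts Lemma~\ref{coset0}. Thus $a_u\notin E_0$ whenever $\ell(u)\ge2$. For $u\in\{s,t\}$, Lemma~\ref{coset0} lets us choose $p,v$ to make the right side of \eqref{cube} nonzero. So $a_s,a_t\notin E_1$.

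Suppose $[e,rs]$ is flat. Then $h_1(e,s)$ is a multiple of $\alpha_r$, so $zx$ kills $T(e,rs)$. It also kills the tensors of $st$, $ts$ and $rt$, so it is a relation on $[e,r\omega]$. Lemma~\ref{rules}(b) for $[u,rv]$ gives $x(h_1(u,v))=0$ when $\ell(u)\ge2$. Hence $E_1=E(rt)$, which contains $a_t$, a contradiction. So $[e,rs]$ is not flat, and $a_s\in E(rs)$ is not a multiple of $\alpha_s$. Thus $a_s\notin E_0$. The same argument applies to $t$, proving (b).

In (c), Lemma~\ref{dihedral} handles $h_0(u,v)$. Then Lemma~\ref{rules}(c) for $[u,rv]$ handles $h_1(u,v)$, since $a_v$ is not a multiple of it.
\end{proof}

For $0\le k\le m-1$, let $\rho_k$ be the label of $(0,s_{k+1})\lessdot(2,t_k)$. For $k\ge1$, the diamonds $[(0,s_k),(2,t_k)]$ and $[(0,t_k),(2,t_k)]$ give
\begin{align}
\rho_{k-1}\,h_2(t_{k-1},t_k)&=-h_0(s_k,s_{k+1})\,\rho_k,\label{D1}\\
a_{t_k}\,b_{t_k}&=-h_0(t_k,s_{k+1})\,\rho_k.\label{D2}
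\end{align}
These hold for the wedge product and for the Clifford product of any relation on $[e,sr\omega]$. A nonzero such relation exists: the interval has only the five elements $st,ts,rs,sr,rt$ of length two, while quadratic forms on $E$ have dimension six. If $rt=tr$, it is a relation on all of $P$.

\begin{lemma}\label{coset2}
\begin{enumerate}
\item[(a)] For $k\ge2$, the three labels entering $(2,s_k)$ form a basis. All labels $h_2(u,v)$ lie in $E_2$.
\item[(b)] If some $\rho_k$ lies in $E_0$, then for the least such $k$ we have $k\ge2$ and $\rho_k=0$. Moreover, $\rho_{k-1}$ is then a multiple of $h_2(t_{k-1},t_k)$, and both $h_2(t_{k-1},t_k)$ and $a_{t_k}$ are isotropic for every relation on $[e,sr\omega]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion of (a) follows from \eqref{covers}. The second follows by descending along the elements $(2,s_k)$ with Lemma~\ref{rules}(a).

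By Lemma~\ref{coset1}(b) for the mirror, $[e,sr]$ is not flat, so $\rho_0\notin E_0$. Let $k\ge1$ be least with $\rho_k\in E_0$. Since $\rho_{k-1},a_{t_k}\notin E_0$, the diamonds \eqref{D1} and \eqref{D2} make $\rho_k$ a multiple of both labels entering $s_{k+1}$. So $\rho_k=0$. The element $(2,t)=srt$ has three coatoms, so $k\ge2$. The other three labels entering $(2,t_k)$ then form a basis. In particular, the left sides of \eqref{D1} and \eqref{D2} are vanishing products of nonzero vectors. The two factors of such a product are proportional and isotropic.
\end{proof}

\begin{lemma}\label{bottom}
Neither $[e,st]$ nor $[e,ts]$ is flat.
\end{lemma}

\begin{proof}
By passing to the mirror, it suffices to treat $[e,st]$. Suppose it is flat. Then $h_0(s,st)$ and $h_0(t,st)$ are nonzero multiples of $\alpha_s$ and $\alpha_t$. The bottom labels of $[s,rst]$ span $E(rs)$, and those of $[t,rst]$ span $E(rt)$. Hence $a_{st}$ is a nonzero multiple of $\alpha_r$. Together with $h_1(s,st)$ it spans $E(rs)$, and together with $h_1(t,st)$ it spans $E(rt)$.

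The diamonds $[st,srst]$ and $[rt,srst]$ have the same independent top labels $b_{st}$ and $h_2(t,st)$. Their span contains $a_{st}$, $h_1(t,st)$, $\rho_1$ and $b_t$. It therefore equals $E(rt)$.

We claim that $b_{st}\notin\QQ\alpha_r$. Otherwise $h_2(t,st)\notin E(rs)$, while the diamond $[rs,srst]$ gives $h_2(s,st)\in E(rs)$. Since $h_2(e,s)\in E(rs)$ as well, $[sr,srst]$ is flat. So $h_2(e,t)$ is a multiple of $h_2(t,st)$. All three labels $\rho_1,b_t,h_2(e,t)$ entering $srt$ then lie in $E(rt)$, contradicting Condition 1.

Thus $b_{st}\notin E(rs)$. The bottom labels of $[rs,srst]$ lie in $E(rs)$, so $h_1(s,st)=\kappa b_s$ for some $\kappa$. Let $Q$ be a nonzero relation on $[e,sr\omega]$. That diamond gives $b_s(h_2(s,st)+\kappa b_{st})=0$, so $b_s$ is isotropic. As $b_s$ enters $srs$, Lemma~\ref{dihedral} shows that $Q$ vanishes on $E(rs)$. Write $Q=y\lambda$. Lemma~\ref{rules}(b) for $[e,st]$ and $[e,rt]$ gives $\lambda(\alpha_t)=\lambda(a_t)=0$, so we may take $Q=xy$.

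Lemma~\ref{rules}(b) now shows that $[e,ts]$ is flat too. As above, $a_{ts}$ is a multiple of $\alpha_r$. The diamonds $[st,rsts]$ and $[ts,rsts]$ then force $a_{sts}\in\QQ\alpha_r$. The labels $h_1(st,sts)$ and $h_1(ts,sts)$ are anisotropic by Lemma~\ref{coset1}(c). Since $b_{st}\in E(rt)$ is isotropic, the diamond $[(1,st),(2,sts)]$ shows that $b_{sts}$ is isotropic.

Now $\alpha_r$ spans the radical of $Q$. So in a plane spanned by $\alpha_r$ and an anisotropic vector, only the multiples of $\alpha_r$ are isotropic. The plane spanned by $b_{sts}$ and $h_2(ts,sts)$ is of this kind, since it contains $a_{sts}$ and $h_1(ts,sts)$. Hence $b_{sts}\in\QQ\alpha_r$. The plane spanned by $b_{sts}$ and $h_1(st,sts)$ is then of this kind too, and it contains $b_{st}$. So $b_{st}\in\QQ\alpha_r$, contrary to the claim.
\end{proof}

\section{Spinor lemmas}\label{spinors}

By Lemma~\ref{coset0}, the quadratic forms on $E_0$ that kill $T(e,st)$ and $T(e,ts)$ are the multiples of one nonzero form $q$. In this section, $Q$ is a relation on a lower ideal containing the cosets under discussion, and $Q$ restricts to $q$.

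Put $A_i=\Lambda E_i$. Let $\Pi_i(u)\in\Cl$, defined up to sign, be the product of the labels along a saturated chain from $(i,u)$ to $(i,\omega)$. The algebra $A_0$ and the elements $\Pi_0(u)$ depend only on $q$.

By Lemma~\ref{dihedral}, $\Pi_0(v)$ is invertible when $\ell(v)\ge2$. For such $v$, the two labels entering $v$ are independent, and $\Pi_0(u)=\pm h_0(u,v)\Pi_0(v)$ for $u\lessdot v$. Also $\Pi_0(e)=\pm\alpha_sh_0(s,v)\Pi_0(v)$ for $v\in\{st,ts\}$, where $\alpha_sh_0(s,v)$ is not a scalar by Lemma~\ref{bottom}. We therefore obtain well-defined points
\[p_u=[\Pi_0(u)]\in\PP(A_0^+)\sqcup\PP(A_0^-)\]
on two rational projective lines, and they satisfy
\begin{equation}\label{distinct}
p_{s_k}\ne p_{t_k}\quad(1\le k\le m-1),\qquad p_e\ne p_{st},\qquad p_e\ne p_{ts}.
\end{equation}

\begin{definition}
The letter $s$ is \emph{tame} if at least one of the following holds.
\begin{enumerate}
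\item[(N)] Some involution $g_s$ of $\PP(A_0^+)\sqcup\PP(A_0^-)$ exchanges the two lines by projective isomorphisms over $\QQ$ and satisfies $g_s(p_u)=p_{su}$ for all $u\in D$.
\item[(P)] $p_{s_{m-2}}=p_\omega$.
\end{enumerate}
Tameness of $t$ is defined symmetrically.
\end{definition}

Note that (P) holds if $[s_{m-2},\omega]$ is flat, since $\Pi_0(s_{m-2})$ is then a scalar.

\begin{proposition}\label{restriction}
If $s$ and $t$ are both tame, then $m=6$.
\end{proposition}

\begin{proof}
If both satisfy (P), then $p_{s_{m-2}}=p_{t_{m-2}}$. If $s$ satisfies (P) and $t$ satisfies (N), applying $g_t$ gives $p_{t_{m-1}}=p_{s_{m-1}}$, and likewise with the letters exchanged. These contradict \eqref{distinct}, so both letters satisfy (N).

The map $\varphi=g_sg_t$ preserves each line, and $g_s$ conjugates its action on one line to the inverse of its action on the other. Since $(st)^kt_k=s_k$, we have $\varphi^k\ne1$ for $1\le k<m$. The point $p_t$ is fixed by $\varphi^m$ but not by $\varphi$. A M\"obius transformation with a nonfixed periodic point has order equal to the period. So $\varphi$ has order $m$ in $PGL_2(\QQ)$. Its invariant ${\rm tr}^2/\det$ is rational and equals $4\cos^2(\pi j/m)$ for some $j$ prime to $m$. As $m\ge5$, this forces $m=6$.
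\end{proof}

Say the cosets are \emph{linked up to $i$} if for each $1\le j\le i$ we have $c_j\notin E_{j-1}$ and all $\Pi_j(u)$ lie in $A_j$. By Lemma~\ref{coset1}, they are linked up to 1.

\begin{lemma}\label{transport}
Suppose the cosets are linked up to $i$. Then all $\Pi_i(u)$ are nonzero, and there are projective isomorphisms $\PP(A_0^\pm)\to\PP(A_i^\pm)$ taking $p_u$ to $[\Pi_i(u)]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{nondeg}, the equation $\langle Xc_j,Y\rangle=0$ defines isomorphisms $\PP(A_{j-1}^\pm)\to\PP(A_j^\pm)$, and $Xc_j\ne0$ for nonzero $X\in A_{j-1}$. Now $\Pi_{j-1}(u)c_j=\pm\gamma\,\Pi_j(u)$, where $\gamma$ is the vertical label at $u$. So $\Pi_j(u)\ne0$ by induction, and \eqref{pairing} shows that the isomorphisms take $[\Pi_{j-1}(u)]$ to $[\Pi_j(u)]$.
\end{proof}

Cosets $i,i+1,i+2$ form a \emph{triangle with letter $s$} if $(i,su)\lessdot(i+2,u)$ whenever $su>u$, and similarly for $t$. By \eqref{covers}, the triangles $012$ and $345$ have letter $s$, while $123$ and $234$ have letter $t$. The next two lemmas are stated for $s$, and hold for $t$ with the letters exchanged. In both we write
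\[a=c_{i+1},\quad b=c_{i+2},\qquad L=A_iab,\quad L'=A_{i+1}b,\quad L''=A_{i+2}.\]

\begin{lemma}\label{involution}
Suppose $i,i+1,i+2$ form a triangle with letter $s$, and the cosets are linked up to $i+2$. If $\langle Xab,Z\rangle$ is nondegenerate on $A_i\times A_{i+2}$, then $s$ satisfies {\rm(N)}.
\end{lemma}

\begin{proof}
Given a nonzero homogeneous $X\in A_i$, solve successively
\[\langle Xa,Y\rangle=0,\qquad\langle Yb,Z\rangle=0,\qquad\langle\widehat Xab,Z\rangle=0.\]
Here $Y\in A_{i+1}$ and $Z\in A_{i+2}$ have the parity of $X$, and $\widehat X\in A_i$ has the opposite parity. Nonzero solutions are unique up to scalars, so $g[X]=[\widehat X]$ defines projective isomorphisms exchanging $\PP(A_i^+)$ and $\PP(A_i^-)$. If $su>u$, then $\Pi_i(su)ab$ is a vector times $\Pi_{i+2}(u)$. By \eqref{pairing}, $g[\Pi_i(u)]=[\Pi_i(su)]$. In view of Lemma~\ref{transport}, it remains to prove that $g^2=1$.

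This is a statement about $Q,a,b$ and three planes only. The three pairings vary continuously with $Q$ and stay nondegenerate under a small perturbation. So we may assume $Q(b)\ne0$. Then $L,L',L''$ are pairwise transversal Lagrangians. Write $\xi=Xab$ and $\eta=\widehat Xab$, and decompose $\xi=\xi'+\xi''$ and $\eta=\eta'+\eta''$ along $L'\oplus L''$. The first equation gives $\langle\xi'',Yb\rangle=0$, so $Z$ is proportional to $\xi''$. Thus $g[X]=[\widehat X]$ exactly when $\langle\eta',\xi''\rangle=0$. This expression is Kashiwara's form of the triple (see \cite{LV}). It is symmetric in $\xi$ and $\eta$, because
\[0=\langle\eta,\xi\rangle=\langle\eta',\xi''\rangle-\langle\xi',\eta''\rangle.\qedhere\]
\end{proof}

\begin{lemma}\label{triangle}
Suppose $i,i+1,i+2$ form a triangle with letter $s$, the cosets are linked up to $i+1$, and $b$ is anisotropic.
\begin{enumerate}
\item[(a)] The cosets are linked up to $i+2$.
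\item[(b)] If $i\ge1$ and $(i+2,e)$ covers some $(i-1,v)$ with $\ell(v)=2$, then $s$ is tame.
\end{enumerate}
\end{lemma}

\begin{proof}
Let
\[X_u=\Pi_i(u)ab,\qquad Y_u=\Pi_{i+1}(u)b,\qquad Z_u=\Pi_{i+2}(u).\]
These are the products of labels from $(i,u)$, $(i+1,u)$ and $(i+2,u)$ up to $(i+2,\omega)$. They are nonzero, and by \eqref{pairing} the products at the two ends of a cover are orthogonal. Write $\equiv$ for proportionality. The spaces $L,L'$ are transversal Lagrangians, and the $X_u$ and $Y_u$ inherit \eqref{distinct} by Lemma~\ref{transport}. We use two facts repeatedly.
\begin{itemize}
\item If a homogeneous element is orthogonal to two independent elements of the opposite parity in one of $L,L',L''$, then it lies in that Lagrangian.
\item A nonzero element of $L'$ having the parity of $Y_u$ and orthogonal to $X_u$ is $\equiv Y_u$. The same holds with the roles of $L$ and $L'$ exchanged.
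\end{itemize}

\emph{Step 1: $Z_{t_k}\notin L'$ for $0\le k\le m-1$.} Suppose $Z_{t_k}\in L'$. It is orthogonal to $X_{s_{k+1}}$, so $Z_{t_k}\equiv Y_{s_{k+1}}$. If $k<m-1$, then $Z_{t_{k+1}}$ is orthogonal to $Y_{s_{k+1}}$ and $Y_{t_{k+1}}$, so it also lies in $L'$. Eventually $Z_{t_{m-1}}\equiv Y_\omega=b$. This is impossible, as $Z_{t_{m-1}}\in E_{i+2}$.

\emph{Step 2: $b\notin E_{i+1}$.} Otherwise $L'=A_{i+1}$ contains $Z_\omega=1$. Suppose $Z_{s_{k+1}}\in L'$ for some $0\le k\le m-1$. The elements $Y_{s_{k+1}}$ and $Z_{t_k}$ are independent by Step 1. Their orthogonal complement in the opposite parity is two-dimensional, so it is spanned by $X_{s_{k+1}}$ and $Y_{t_k}$. It contains $Z_{s_{k+1}}$, and hence $Z_{s_{k+1}}\equiv Y_{t_k}$. If $k\ge1$, then $Z_{s_k}$ is orthogonal to $Y_{t_k}$ and $Y_{s_k}$, so $Z_{s_k}\in L'$.

Descending from $k=m-1$, we obtain $Z_{sts}\equiv Y_{ts}$ and $Z_s\equiv Y_e$. These are independent by \eqref{distinct}, and $Z_{ts}$ is orthogonal to both. Thus $Z_{ts}\in L'$, contradicting Step 1.

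\emph{Step 3: all $Z_u$ lie in $L''$.} This is clear when $\ell(u)\ge m-1$. By Step 2 and Lemma~\ref{nondeg}, $L'$ and $L''$ are transversal. Suppose $Z_{s_k},Z_{t_k}\in L''$ with $1\le k\le m-1$. They are independent, being orthogonal to $Y_{s_k}$ and $Y_{t_k}$ respectively. So $Z_u\in L''$ for $\ell(u)=k-1$. This proves (a), and the $Z_u$ now inherit \eqref{distinct} as well.

\emph{Step 4: proof of (b).} Taking orthogonal complements shows that the even and odd parts of $L\cap L''$ have the same dimension. If it is zero, Lemma~\ref{involution} gives (N).

Suppose it is two, so that $L=L''$. Then $Z_u\equiv X_u$ for all $u$, as both are orthogonal to $Y_u$. Taking $u=\omega$ shows that $ab$ is a nonzero scalar, and hence $Z_e\equiv\Pi_i(e)$. The cover $(i-1,v)\lessdot(i+2,e)$ gives $\langle\Pi_{i-1}(v)c_i,\Pi_i(e)\rangle=0$. By the proof of Lemma~\ref{transport}, this means $p_v=p_e$, contradicting \eqref{distinct}.

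Finally suppose it is one. If $Z_{t_k}\in L$ with $1\le k\le m-1$, then $Z_{t_k}\equiv X_{t_k}$. So $Z_{t_{k-1}}$ is orthogonal to $X_{t_k}$ and $X_{s_k}$, and lies in $L$. If this happened for some $k\ge2$, then $L\cap L''$ would contain $Z_{ts}$ and $Z_e$, which are independent and have the same parity. Hence, for $k=m-3$ and $k=m-1$, the element $Z_{t_k}$ and a vector of $L$ span one graded piece of $L''$. The element $X_{s_{k+1}}$ is orthogonal to both, so it lies in $L\cap L''$. Therefore $X_{s_{m-2}}\equiv X_\omega$, which is (P).
\end{proof}

\section{Proof of the classification}\label{proofs}

\subsection{Recovering the reflections}\label{comb-theorem}

There are two cases, according to whether $b_e=c(r,sr)$ lies in $E_1$. The following identity, from the interval $[(0,s_{m-2}),(2,t_{m-1})]$, is used in both:
\begin{multline}\label{ladder}
\rho_{m-3}\wedge h_2(t_{m-3},t_{m-2})\wedge h_2(t_{m-2},t_{m-1})\\
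=\pm\,h_0(s_{m-2},s_{m-1})\wedge h_0(s_{m-1},\omega)\wedge\rho_{m-1}.
\end{multline}

\begin{proposition}\label{case1}
If $b_e\in E_1$, then $s$ is tame. If also $rt=tr$, then $t$ is tame.
\end{proposition}

\begin{proof}
Let $z_1$ be a linear form with kernel $E_1$. The labels from $r$ to $rs$, $rt$ and $sr$ lie in $E_1$, so $Q=zz_1$ is a relation on $[e,sr\omega]$. Its anisotropic vectors are those outside $E_0\cup E_1$, and these include $a_u$ for $u\ne e$. By Lemma~\ref{coset2}(b), no $\rho_k$ lies in $E_0$.

For $2\le j\le m$, Lemma~\ref{rules}(b) for $[(0,s_j),(2,s_j)]$ reads
\[z(a_{s_j})z_1(b_{s_j})+z(\rho_{j-1})z_1(h_2(t_{j-1},s_j))=0.\]
So both top labels of this diamond lie in $E_1$, or neither does. Their span contains $a_{s_j}\notin E_1$, and therefore
\begin{equation}\label{outside}
b_{s_j}\notin E_1,\qquad h_2(t_{j-1},s_j)\notin E_1\qquad(2\le j\le m).
\end{equation}
In particular $E_2\ne E_1$. Lemma~\ref{rules}(b) for the diamond \eqref{D1} puts each $h_2(t_{k-1},t_k)$ on the line $E_1\cap E_2$. The left side of \eqref{ladder} is thus zero. So $[s_{m-2},\omega]$ is flat, and $s$ is tame.

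Now assume $rt=tr$, so that $Q$ is a relation on $P$. Apply Lemma~\ref{coset1} to the mirror. Lemma~\ref{rules}(b) for the diamonds $[u,vr]$, with $u\lessdot v$ in $D$, shows that the plane of the coset $Dr$ is again $E_1$. Hence $c(u,ur)$ is anisotropic for $u\ne e$. Since $c(r,rs)\in E_1$, the mirror also satisfies the hypothesis of this proposition.

Let $\sigma_k$ label $(0,t_{k+2})\lessdot(3,t_k)$. Then $\rho_1=c(st,str)$ and $\sigma_1=c(tst,tstr)$ are anisotropic. For $k\ge2$ we use Lemma~\ref{control} and induction.
\begin{itemize}
\item Below $(2,t_k)$, the coatom $(0,s_{k+1})$ controls $(1,t_k)$ via $(0,t_k)$, and $(2,t_{k-1})$ via $(0,s_k)$. So $\rho_k$ is anisotropic.
\item Below $(3,t_k)$, for $k\le m-2$, the coatom $(0,t_{k+2})$ controls $(2,t_k)$ via $(0,s_{k+1})$, and $(3,t_{k-1})$ via $(0,t_{k+1})$. So $\sigma_k$ is anisotropic.
\end{itemize}

Put $k=m-2$, and suppose $[t_k,\omega]$ is not flat. Since $\sigma_k\notin E_0$, the labels along a maximal chain of $[(0,t_k),(3,t_k)]$ are independent. In particular $b_{t_k}$ and $d_{t_k}$ are independent. Both lie in $E_1$, by Lemma~\ref{rules}(b) for $[(0,t_k),(2,t_k)]$ and $[(0,s_{k+1}),(3,t_k)]$. Let $f_j$ label $(1,t_{j+1})\lessdot(3,s_j)$. The diamond $[(1,t_k),(3,t_k)]$ shows that $f_{k-1}\in E_1\setminus\{0\}$.

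Suppose $f_j\in E_1\setminus\{0\}$ with $j\ge2$. By \eqref{outside} and the diamond $[(1,s_j),(3,s_j)]$, the vector $f_j$ is a multiple of $h_1(s_j,t_{j+1})$. It is therefore independent of $h_1(t_j,t_{j+1})$. The diamond $[(1,t_j),(3,s_j)]$ then gives $f_{j-1}\in E_1\setminus\{0\}$.

We conclude that $f_1=c(rts,tsrs)$ lies in $E_1$. But in the mirror this is the label $h_2(t,st)$, which lies outside $E_1$ by \eqref{outside}. So $[t_{m-2},\omega]$ is flat, and $t$ is tame.
\end{proof}

\begin{proposition}\label{case2}
Suppose $b_e\notin E_1$. Then some relation $Q$ on $[e,sr\omega]$ restricts to $q$, and the cosets are linked up to $2$. Moreover, $s$ is tame or $[s,srs]$ is flat.
\end{proposition}

\begin{proof}
Let $Q$ be a nonzero relation on $[e,sr\omega]$. If it vanished on $E_0$, we could write $Q=z\lambda$. Lemma~\ref{rules}(b) for the diamonds $[u,rv]$ and $[e,sr]$ would show that $\lambda$ kills $E_1$ and $b_e$, so $\lambda=0$. We may therefore scale $Q$ to restrict to $q$.

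For $\ell(u)\ge2$, the labels $h_0(u,v)$ and $h_1(u,v)$ are anisotropic by Lemma~\ref{coset1}(c). So is $h_2(u,v)$. Indeed, for $v=s_k$ this follows from Lemma~\ref{rules}(c) in $[(1,u),(2,s_k)]$, whose top labels are independent. For $v=t_k$ with $k<m$, it then follows from the norm identity in $[(2,u),(2,s_{k+1})]$.

Suppose $b_\omega\in E_1$. If it were independent of both labels $h_1(v,\omega)$, the diamonds $[(1,v),(2,\omega)]$ would give $E_2=E_1$, whereas $b_\omega\notin E_2$. So it is a multiple of one of them, and is anisotropic. Lemma~\ref{triangle}(a) now gives $b_\omega\notin E_1$, a contradiction. Together with Lemma~\ref{coset2}(a), this shows that the cosets are linked up to 2.

First suppose some $\rho_k$ lies in $E_0$. In Lemma~\ref{coset2}(b), the label $h_2(t_{k-1},t_k)$ is isotropic, so $k=2$ and $\rho_1\in E_2$. The top labels $\rho_1,h_2(e,t)$ of $[s,srt]$ are independent, so $E_2$ contains $\rho_0$ and $h_0(s,st)$. The latter is not in $E(rs)$, by Lemma~\ref{bottom}. Thus $\rho_0$ and $h_2(e,s)$ both lie on the line $E_2\cap E(rs)$, and $[s,srs]$ is flat.

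Now suppose no $\rho_k$ lies in $E_0$. Assume first that $\rho_{m-1}\notin E_2$, and put $h=h_2(t_{m-1},\omega)$. Since $a_\omega b_\omega=-\rho_{m-1}h$, we have
\[\langle Xa_\omega b_\omega,Z\rangle=-\langle X\rho_{m-1},Zh\rangle.\]
This is nondegenerate on $A_0\times A_2$ by Lemma~\ref{nondeg}, as $h$ is invertible in $A_2$. Lemma~\ref{involution} gives (N).

It remains to treat $\rho_{m-1}\in E_2$. Suppose $\rho_k\in E_2$ with $k\ge3$. If $\rho_k$ were a multiple of the invertible vector $h_2(t_{k-1},t_k)$, then \eqref{D1} would give $\rho_{k-1}\in E_0$. So these two vectors span $E_2$, and $\rho_{k-1}\in E_2$. It follows that $\rho_{m-3}\in E_2$. The left side of \eqref{ladder} vanishes, and (P) holds.
\end{proof}

\begin{proposition}\label{case3}
Suppose $b_e\notin E_1$ and $rt=tr$. Then $t$ is tame. If also $m(r,s)=3$, then $s$ is tame.
\end{proposition}

\begin{proof}
The form $Q$ of Proposition~\ref{case2} is a relation on $P$. We show that $c_3$, $c_4$ and $c_5$ are anisotropic, using Lemma~\ref{control}, Lemma~\ref{coset1}(c) and induction on $k$. In each item below, controlled elements that do not exist are omitted. By \eqref{covers}, at most one other coatom is left uncontrolled.
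\begin{itemize}
\item Below $(3,t_k)$, for $1\le k\le m$, the coatom $(2,t_k)$ controls $(0,t_{k+2})$ via $(0,s_{k+1})$. For $k\ge2$ it also controls $(3,t_{k-1})$ via $(2,t_{k-1})$. So each $d_{t_k}$ with $k\ge1$ is anisotropic, including $c_3$.
\item Below $(4,t_k)$, for $0\le k\le m$, the coatom $(3,t_k)$ controls $(0,s_{k+3})$ via $(0,t_{k+2})$, and $(4,t_{k-1})$ via $(3,t_{k-1})$. So the vertical label entering each $(4,t_k)$ is anisotropic, including $c_4$.
\item Let $m(r,s)=3$. Below $(5,t_k)$, for $0\le k\le m-1$, the coatom $(3,s_{k+1})$ controls $(4,t_k)$ via $(3,t_k)$. It also controls $(1,s_{k+3})$ via $(1,t_{k+2})$, and $(5,t_{k-1})$ via $(3,s_k)$. So the label of $(3,s_{k+1})\lessdot(5,t_k)$ is anisotropic.
\item Below $(5,\omega)$, the coatom $(4,\omega)$ controls $(5,t_{m-1})$ via $(3,\omega)$. So $c_5$ is anisotropic.
\end{itemize}
Apply Lemma~\ref{triangle} to the triangle $123$. Since $(3,e)$ covers $(0,ts)$, the letter $t$ is tame. If $m(r,s)=3$, apply the lemma next to $234$ and then to $345$. Since $(5,e)$ covers $(2,st)$, the letter $s$ is tame.
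\end{proof}

\begin{theorem}\label{obstruction}
Suppose $m\ne6$ and $P$ has a Chevalley labeling. Then:
\begin{enumerate}
\item $[s,srs]$ is flat, or else $m(r,t)\ge3$ and $[t,trt]$ is flat;
\item $(m(r,s),m(r,t))\ne(3,2)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose (1) fails. Propositions~\ref{case1} and~\ref{case2} show that $s$ is tame. If $m(r,t)\ge3$, the same propositions with $s$ and $t$ exchanged show that $t$ is tame. If $m(r,t)=2$, then $t$ is tame by Propositions~\ref{case1} and~\ref{case3}. If (2) fails, then both letters are tame by Propositions~\ref{case1} and~\ref{case3}. In every case Proposition~\ref{restriction} gives $m=6$, a contradiction.
\end{proof}

\subsection{Existence and nonexistence of varieties}

We now return to an arbitrary Coxeter group $W$.

\begin{proof}[Proof of Theorem~\ref{main}]
Assume (1). A lower interval involves finitely many simple reflections, and it is a product of lower intervals in the irreducible components. A lower interval in a dihedral group is isomorphic to one in the infinite dihedral group. So each factor is a lower interval in a crystallographic group of finite rank, which is the Weyl group of a Kac--Moody group. The corresponding Schubert variety is projective and realizes the interval, and its cell closures are normal \cite[Ch.~7 and Theorem 8.2.2]{Ku}. Taking products gives (2) and (3).

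If (1) fails, some irreducible component of rank at least three contains $s,t$ with $m(s,t)=m$ finite, $m\ge5$ and $m\ne6$. By connectedness of the diagram, after possibly exchanging $s$ and $t$, there is a third simple reflection $r$ with $m(r,s)\ge3$. Choose $w\in\langle r,s,t\rangle$ above all elements of length at most $m+5$ in that subgroup.

Suppose $[e,w]$ is realized as in (2) or (3). Theorem~\ref{criterion} gives a Chevalley labeling. The cell closure $X_{srs}$ is normal, and the two labels entering $srs$ are independent. By \eqref{normal}, $[s,srs]$ is not flat. The same holds for $[t,trt]$ when $m(r,t)\ge3$. This contradicts Theorem~\ref{obstruction}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
For the second assertion, choose $w$ as in the preceding proof. A projective variety realizing $[e,w]$ would give a Chevalley labeling, contradicting Theorem~\ref{obstruction}(2).

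The groups $H_3$ and $H_4$ contain such a triple $r,s,t$ with $m=5$. A projective variety realizing all of Bruhat order has cell closures realizing every lower interval, so none exists when $H_3$ or $H_4$ is a component. Every other finite irreducible Coxeter group is crystallographic or dihedral, and Theorem~\ref{main} supplies the variety.
\end{proof}

\end{document}
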